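\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Md}{\mathcal{M}_d}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Fbar}{\overline{F}}
\newcommand{\hhat}{\hat{h}}
\newcommand{\hcrit}{h_{\mathrm{crit}}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\rad}{rad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

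\begin{document}

\title[Special subvarieties are almost all of general type]{Height bounds and the canonical class of special subvarieties in the moduli space of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A subvariety of the moduli space of rational maps of degree $d$ is special if post-critically finite maps are Zariski dense in it. We prove that for each $d$, all but finitely many special subvarieties of positive dimension are of general type, and that only finitely many are covered by curves of any given gonality. It follows that only finitely many special curves have infinitely many algebraic points of a given degree. The Bombieri--Lang conjecture gives the corresponding statement in every dimension. These results extend the finiteness theorem of Benedetto, Ingram, Jones, and Levy from special points to special subvarieties. The proof combines Arakelov's inequality with non-archimedean dynamics to turn a long relation between critical orbits into positivity of the cotangent bundle.
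\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A rational map of degree $d\geq 2$ is \emph{post-critically finite} (PCF) when each of its critical points is preperiodic. An irreducible closed subvariety of the moduli space $\Md$ is \emph{special} when PCF maps are Zariski dense in it. Examples include $\Md$ itself, the locus of polynomials, and the components of the curves $\mathrm{Per}_n(0)\subseteq\mathcal{M}_2$ on which a critical point has period $n$. Baker and DeMarco \cite{BD} conjectured that the special subvarieties are exactly those cut out by dynamical relations among the critical points. This dynamical Andr\'e--Oort conjecture has recently been proved by Ji and Xie \cite{JXdao}.

We are concerned with the geometry and arithmetic of the special subvarieties themselves. In dimension zero, Benedetto, Ingram, Jones, and Levy \cite{BIJL} showed that the special points other than flexible Latt\`es maps have bounded height, so that only finitely many have a given degree over $\QQ$. In positive dimension, the supply of algebraic points is expected to be governed by the canonical class and the gonality. Our main result says that both tend to infinity. Fix a closed embedding of the affine variety $\Md$ in an affine space over $\QQ$, and let $H$ be the hyperplane class on its projective closure $\overline{\mathcal{M}}_d$.

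\begin{theorem}\label{th:main}
For each $d\geq 2$, all but finitely many special subvarieties of $\Md$ of positive dimension are of general type. More precisely, given $\kappa>0$, all but finitely many such subvarieties $V$ have the following two properties.
\begin{enumerate}
\item[(a)] If $X$ is a resolution of the closure of $V$ in $\overline{\mathcal{M}}_d$, then $K_X-\kappa H$ is big.
\item[(b)] Outside a proper closed subset of $V$, every irreducible curve in $V$ has gonality greater than $\kappa$.
\end{enumerate}
\end{theorem}

For instance, among all rational and elliptic curves in $\Md$, of whatever degree, only finitely many contain infinitely many PCF maps.

Under the analogy between PCF maps and abelian varieties with complex multiplication, Theorem~\ref{th:main} corresponds to the growth of the gonality of modular curves \cite{abramovich}, and to the theorems of Abramovich and V\'arilly-Alvarado \cite{AVA} and Brunebarbe \cite{brunebarbe} on varieties with large level structure. Those results concern covers of a fixed space. The special subvarieties of $\Md$ do not form such a tower, and they come with no locally symmetric uniformization.

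The closest dynamical result is due to DeMarco, Mavraki, and Ye \cite{DMY}, who proved that only finitely many special subvarieties of positive dimension have a given projective degree. Large degree does not prevent a variety from being rational, whereas part~(b) above forces the degree to be large. Growth of gonality is also known for curves of preperiodic points lying over a \emph{fixed} one-parameter family, by work of Doyle and Poonen \cite{DP} for $z^d+c$ and of Ji and Xie \cite{JXgon} in general.

On the arithmetic side we obtain the following extension of \cite[Theorem~1.1]{BIJL}.

\begin{cor}\label{cor:arith}
Fix $d\geq 2$ and $D\geq 1$.
\begin{enumerate}
\item[(a)] Only finitely many special curves in $\Md$ have infinitely many points of degree at most $D$ over $\QQ$.
\item[(b)] Assume the Bombieri--Lang conjecture, that rational points are never Zariski dense on a positive-dimensional variety of general type over $\QQ$. Then only finitely many special subvarieties of $\Md$ of positive dimension have a Zariski dense set of points of degree at most $D$.
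\end{enumerate}
\end{cor}

Both results come from a height bound over function fields. Let $X$ be a smooth complex projective variety of positive dimension, with function field $F$. Let $\alpha$ be a \emph{movable} class on $X$, that is, a real curve class with non-negative degree on every effective divisor. Weighting each prime divisor $P$ by $\alpha\cdot P$ gives $F$ a product formula, and hence gives a height $h$ on $\Md(\Fbar)$; see Section~\ref{sec:heights}. We measure the positivity of the cotangent bundle by
\[
s_\alpha=\max\Big\{0,\ \sup_{0\neq G\subseteq\Omega_X}\frac{\alpha\cdot c_1(G)}{\rank G}\Big\}.
\]
If $X$ is a curve of genus $q$ and $\alpha=[X]$, then $s_\alpha=\max\{0,2q-2\}$. The \emph{degree} of an $\Fbar$-point $z$ is $[F(z):F]$.

\begin{theorem}\label{th:height}
Fix $d\geq 2$, $D\geq 1$, and $\kappa>0$. All but finitely many special subvarieties $V\subseteq\Md$ have a dense open subset $V^\circ$ such that
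\begin{equation}\label{eq:goal}
\kappa\, h(z)\leq s_\alpha
\end{equation}
for every pair $(X,\alpha)$ and every $z\in V^\circ(\Fbar)$ of degree at most $D$.
\end{theorem}

The method also applies to subvarieties that are not special. The \emph{critical portrait} of a map $f$ with critical points $c_1,\ldots,c_{2d-2}$, listed with multiplicity, is the set of all $(i,j,m,n)$ with $f^m(c_i)=f^n(c_j)$, taken up to renumbering of the $c_i$. It records the periods and preperiods of the critical points, and also all collisions between infinite critical orbits.

\begin{theorem}\label{th:portraits}
Fix $d\geq 2$ and $D\geq 1$. Only finitely many critical portraits occur among
\begin{enumerate}
\item[(a)] the non-isotrivial maps of degree $d$ over function fields of complex curves of gonality at most $D$, and
\item[(b)] the generic points of those positive-dimensional subvarieties of $\Md$ that are not of general type.
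\end{enumerate}
\end{theorem}

Here is the idea of the proofs. An infinite sequence of exceptions may be assumed to be generic in some subvariety $Z$, and each of them satisfies a critical relation that fails on $Z$. We then distinguish two cases, according to the canonical heights of the critical points.

If one of these heights is small, we have many rational points of small height. They equidistribute at the places of bad reduction, where the Lyapunov exponents add up to the critical height. Expansion therefore forces the points to cluster deeply, and the hyperelliptic curve branched over them has large Faltings height in proportion to its genus. If the heights are not small, we follow the relation backwards until it gives a point of large height on one of finitely many curves of genus at least two. The Kodaira--Parshin construction then gives a Jacobian of large height. In both cases there are few places of bad reduction, so Arakelov's inequality shows that $s_\alpha$ is large.

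Several ideas here are borrowed. The passage from Arakelov inequalities to general type, by way of a theorem of Campana and P\u{a}un, follows Brunebarbe \cite{brunebarbe}. That small points rarely collide at places of good reduction is the principle behind the work of Looper \cite{looper} on uniform boundedness; see also Looper and Yap \cite{LY}. Lemma~\ref{lem:ingram} is a geometric form of a theorem of Ingram \cite{ingram}, and Section~\ref{sec:curves} adapts a rescaling argument of Levin \cite{levin}. We use both main results of \cite{BIJL}: the non-archimedean Fatou theorem in Section~\ref{sec:small}, and the height bound in Section~\ref{sec:curves}.

The results have definite limits. Our finite sets of exceptions are not effective. Corollary~\ref{cor:arith} allows each special curve a finite number of rational points, so it does not bound critical portraits over number fields. Finally, Theorems~\ref{th:main} and~\ref{th:height} and Corollary~\ref{cor:arith} rely on the recent preprint \cite{JXdao} to supply a relation on each special subvariety. Theorem~\ref{th:portraits} does not.

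The article is organized as follows. Section~\ref{sec:heights} sets up heights and deduces Theorem~\ref{th:main} and Corollary~\ref{cor:arith} from Theorem~\ref{th:height}. Section~\ref{sec:background} collects what we need about Hodge bundles and the Berkovich line. Sections~\ref{sec:small} and~\ref{sec:curves} treat the two cases described above, and Section~\ref{sec:proof} proves Theorems~\ref{th:height} and~\ref{th:portraits}.

\section{Background on special subvarieties and heights}\label{sec:heights}

A rational map is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to a Chebyshev polynomial or its negative. The exceptional maps form a closed subset $\cE\subseteq\Md$ of dimension at most one, defined over $\QQ$; see \cite{milnor}. By Thurston rigidity, special subvarieties are defined over $\overline{\QQ}$. Their Galois conjugates are again special.

A point is \emph{wandering} if it is not preperiodic. Two wandering points $a,b$ are \emph{independent} if the orbit of $(a,b)$ under $f\times f$ is Zariski dense in $\PP^1\times\PP^1$. For an irreducible subvariety $V\subseteq\Md$, let $\iota(V)$ be the largest number of pairwise independent wandering critical points of the map at the geometric generic point of $V$.

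\begin{theorem}[\textbf{Ji--Xie}]\label{th:dao}
If $V\not\subseteq\cE$, then $\iota(V)\geq\dim V$, and equality holds if $V$ is special.
\end{theorem}

The inequality follows from the non-vanishing of the bifurcation measure of $V$ \cite[Lemma~6.8]{GOV} and the criterion \cite[Theorem~1.3]{JXdao}. The equality is \cite[Theorem~1.5]{JXdao}, together with the theorem of Medvedev and Scanlon \cite{MS} that for a non-exceptional map, a tuple of pairwise independent points has a Zariski dense orbit.

Now fix $(X,\alpha)$ and $F=\CC(X)$ as in the introduction. Each prime divisor $P$ of $X$ defines an absolute value $e^{-\operatorname{ord}_P}$ on $F$. A \emph{place} of a finite extension $K/F$ is an extension $v$ of one of these absolute values, and its weight is
\[
\frac{[K_v:F_P]}{[K:F]}\,(\alpha\cdot P).
\]
\emph{Every sum $\sum_v$ in this paper is taken with these weights.} The product formula holds, and
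\[
h(x_0:\cdots:x_n)=\sum_v\log\max_i|x_i|_v
\]
is a well-defined height on $\PP^n(\Fbar)$. On an embedded affine variety we put $h(z)=h(1:z)$.

More generally, let $\mathcal{L}$ be a $\QQ$-line bundle on a complex projective variety $Y$, and let $y\in Y(\Fbar)$. Choose a generically finite morphism $\pi:X'\to X$ of smooth projective varieties such that $y$ is a morphism $X'\to Y$, and put
\[
h_{\mathcal{L}}(y)=\frac{\alpha\cdot\pi_*y^*\mathcal{L}}{\deg\pi}.
\]
This height is linear in $\mathcal{L}$, functorial, and non-negative outside the base locus of $\mathcal{L}$, with no error terms. It equals $h$ when $\mathcal{L}=\mathcal{O}(1)$. None of the constants or open sets below depends on $(X,\alpha)$ or on the point $z$.

\begin{lemma}\label{lem:heights}
Let $Z$ be an embedded irreducible affine variety over $\CC$, and let $z\in Z(\Fbar)$.
\begin{enumerate}
\item[(a)] If $q$ is a morphism from an open subset $U\subseteq Z$ to $\PP^n$, then $h(q(z))\leq Ch(z)$ on $U$.
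\item[(b)] If $q:Z\to\AA^n$ is generically finite onto its image, then $h(z)\leq Ch(q(z))$ on a dense open subset of $Z$.
\item[(c)] If $z$ has degree at most $D$, there is a reduced divisor $\Delta_z$ on $X$ with $\alpha\cdot\Delta_z\leq 3D^2h(z)$, such that $z$ is integral and $F(z)/F$ is unramified at all places not above $\Delta_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), cover $U$ by finitely many open sets on which $q$ is given by polynomials. For (b), each coordinate of $z$ is a root of a polynomial whose coefficients are fixed polynomials in $q(z)$, not all zero on a dense open set. The height of a root is at most that of the vector of coefficients.

For (c), a prime divisor $P$ below a pole of $z$ contributes at least $(\alpha\cdot P)/D$ to $h(z)$. Next, some $\CC$-linear combination of the coordinates of $z$ generates $F(z)$, and the discriminant of its minimal polynomial has height at most $2D^2h(z)$. Let $\Delta_z$ consist of the zeros of this discriminant and the divisors below the poles of $z$.
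\end{proof}

By (a), replacing $Z$ with an affine open subset changes $h$ only by a bounded factor. We do this without further comment.

\begin{lemma}\label{lem:CP}
Let $B$ be a big class on $X$ such that $\alpha\cdot B\leq s_\alpha$ for every movable $\alpha$. Then $K_X-B$ is pseudo-effective. In particular, $X$ is of general type.
\end{lemma}

\begin{proof}
If $K_X$ is not pseudo-effective, then $X$ is uniruled \cite{BDPP}. The class $\alpha$ of a general free rational curve has $s_\alpha=0$, since the tangent bundle is nef on that curve, and it has $\alpha\cdot B>0$. This is impossible, so $K_X$ is pseudo-effective.

Campana and P\u{a}un \cite{CP} proved that in this case every torsion-free quotient of $\Omega_X$ has pseudo-effective determinant. Hence $\alpha\cdot c_1(G)\leq\alpha\cdot K_X$ for every subsheaf $G\subseteq\Omega_X$, and so $s_\alpha\leq\alpha\cdot K_X$. Thus $K_X-B$ is non-negative on the movable cone, which is dual to the pseudo-effective cone.
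\end{proof}

We can now explain why Theorem~\ref{th:height} suffices.

\begin{proof}[Proof of Theorem~\ref{th:main} and Corollary~\ref{cor:arith}]
Apply Theorem~\ref{th:height} with $\kappa+1$ in place of $\kappa$ and with $D\geq\kappa$, and let $V$ be a special subvariety of positive dimension that is not one of the exceptions. If $X$ resolves the closure of $V$, the tautological point $z\in V^\circ(F)$ has $h(z)=\alpha\cdot H$. By Lemma~\ref{lem:CP}, $K_X-(\kappa+1)H$ is pseudo-effective, so $K_X-\kappa H$ is big.

A curve in $V$ of gonality at most $D$ that meets $V^\circ$ gives a point of $V^\circ$ of positive height and degree at most $D$ over $\CC(\PP^1)$. This contradicts \eqref{eq:goal}, because $s_\alpha=0$ on $\PP^1$. Theorem~\ref{th:main} follows.

By a theorem of Frey \cite{frey}, based on work of Faltings, a curve with infinitely many points of degree at most $D$ over a number field has gonality at most $2D$. This gives Corollary~\ref{cor:arith}(a).

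For (b), suppose that no Galois conjugate of $V$ is an exception to Theorem~\ref{th:height} for $\kappa=1$ and the given $D$, but that points of degree at most $D$ are dense in $V$. Choose points $p_i\in V$ of a common degree $D'\leq D$ such that every infinite subsequence is dense in $V$. Their Galois orbits are rational points $w_i$ of $\operatorname{Sym}^{D'}\overline{\mathcal{M}}_d$. Let $W$ be a minimal closed subset containing infinitely many $w_i$, and discard the other $w_i$. Then $W$ is geometrically irreducible, defined over $\QQ$, and of positive dimension, and every infinite set of the $w_i$ is dense in it.

Consider the geometric components of the incidence variety in $W\times\overline{\mathcal{M}}_d$ that dominate $W$. The Galois group permutes them transitively, since it is transitive on the fiber over each $w_i$. One of them contains infinitely many $(w_i,p_i)$, and so its image in $\overline{\mathcal{M}}_d$ is the closure of $V$. Thus the points $z_1,\ldots,z_{D'}$ of the generic cycle on $W$ are generic points of conjugates of $V$, and they have degree at most $D$ over $\CC(W)$. On a resolution $X$ of $W$ we have $\sum_jh(z_j)=\alpha\cdot B$, where $B$ is the pull-back of an ample class on the symmetric power. Hence $\alpha\cdot B\leq Ds_\alpha$ for all movable $\alpha$. By Lemma~\ref{lem:CP}, $W$ is of general type, contrary to the Bombieri--Lang conjecture.
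\end{proof}

\section{Background on Hodge bundles and non-archimedean analysis}\label{sec:background}

Let $\lambda$ be the Hodge class on the Satake compactification of $\mathcal{A}_g$; it is ample. For a principally polarized abelian variety $A$ over $\Fbar$, put $h(A)=h_\lambda([A])$. We need the following version of Arakelov's inequality. The argument is standard (compare \cite{brunebarbe}), and we include it because $\alpha$ is an arbitrary movable class.

\begin{prop}\label{prop:arakelov}
Let $A$ be a principally polarized abelian variety of dimension $g$ over a finite extension $K/F$. Let $\Delta$ be a reduced divisor on $X$ such that $K/F$ is unramified and $A$ has good reduction at all places not above $\Delta$. Then
\[
h(A)\leq g\,(s_\alpha+\alpha\cdot\Delta).
\]
\end{prop}

\begin{proof}
We may enlarge $K$, keeping the hypotheses, so that it is Galois over $F$ and the $3$-torsion of $A$ is rational. Choose a smooth projective model $\pi:X'\to X$ of $K$ on which $A$ extends to an abelian scheme outside a simple normal crossings divisor $\Delta'$. We can arrange that every component of $\Delta'$ lies above $\Delta$ or is contracted by $\pi$. Degrees and slopes on $X'$ refer to the movable class $\pi^*\alpha/\deg\pi$, which vanishes on contracted divisors. For movable classes, maximal destabilizing subsheaves exist and are unique, and the maximal slope $\mu_{\max}$ is additive on tensor products \cite{GKP}.

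The local monodromies of $A$ are unipotent. The canonical extension $E$ of its Hodge bundle therefore has degree $h(A)$, and there is a Higgs field
\[
\theta:E\longrightarrow E^\vee\otimes\Omega_{X'}(\log\Delta');
\]
see \cite{FC}. Every subsheaf of the Higgs bundle $E\oplus E^\vee$ killed by the Higgs field has anti-pseudo-effective determinant \cite{zuo}. This applies to $\ker\theta$ and to all subsheaves of $E^\vee$. Hence $\mu_{\max}(E^\vee)\leq 0$, and $\theta(E)$ has degree at least $h(A)$ and rank at most $g$. If $h(A)>0$, as we may assume, then
\[
h(A)/g\leq\mu_{\max}\big(\Omega_{X'}(\log\Delta')\big).
\]

At the generic point of each divisor not contracted by $\pi$, we have $\Omega_{X'}(\log\Delta')\subseteq\pi^*(\Omega_X(\Delta))$. The right side above is thus at most $\mu_{\max}(\pi^*\Omega_X)+\alpha\cdot\Delta$. The degree of a saturated subsheaf of $\pi^*\Omega_X$ is determined by its generic fiber and the places of $K$, so it is invariant under the Galois group. By uniqueness, the generic fiber of the maximal destabilizing subsheaf descends to $F$, where it defines a subsheaf of $\Omega_X$ of the same slope. Therefore $\mu_{\max}(\pi^*\Omega_X)\leq s_\alpha$.
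\end{proof}

For $x,y\in\PP^1(K)$, write $(x|y)_v\geq 0$ for minus the logarithm of their $v$-adic chordal distance. If $x\neq y$, then $\sum_v(x|y)_v=h(x)+h(y)$. We measure the clustering of distinct points $x_1,\ldots,x_N$ at $v$ by
\begin{equation}\label{eq:bdef}
b_v=\frac1N\sum_{i=1}^N\max_{j\neq i}\,(x_i|x_j)_v .
\end{equation}
The point of the next lemma is that its constants do not depend on $N$.

\begin{lemma}\label{lem:hyper}
Let $N\geq 6$ be even, and let $x_1,\ldots,x_N\in\PP^1(K)$ be distinct. Suppose that $K/F$ is unramified, and that the $x_i$ have distinct reductions, at all places not above the reduced divisor $\Delta$. Then
\[
\sum_vb_v\leq 16\,(s_\alpha+\alpha\cdot\Delta)+4\max_ih(x_i).
\]
\end{lemma}

\begin{proof}
Move $x_1,x_2,x_3$ to $\infty,0,1$, let $t_i$ be the images of the other points, and let $A$ be the Jacobian of $y^2=x(x-1)\prod(x-t_i)$. It has dimension less than $N/2$, and good reduction away from $\Delta$. On $\overline{M}_{0,N}$, the formula of Cornalba and Harris \cite{CH} for the Hodge class of this family reads
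\[
8(N-1)\lambda=\sum_{m\text{ even}}m(N-m)B_m+\sum_{m\text{ odd}}(m-1)(N-m-1)B_m ,
\]
where $2\leq m\leq N/2$, and $B_m$ is the sum of the boundary divisors that separate $m$ of the points from the rest. Each coefficient is at least $m(N-m)/4$. The local height at $v$ of a boundary divisor is the length of the corresponding edge in the tree spanned by the $x_i$.

For $t>0$, divide the points into classes $S$ by the relation $(x|y)_v\geq t$. The preceding paragraph gives
\[
32(N-1)\,h(A)\geq\sum_v\int_0^\infty\sum_{2\leq|S|\leq N-2}|S|(N-|S|)\,dt .
\]
The quantity $(N-1)m-2m(m-1)$ is at most $m(N-m)$, and it is negative for $m\geq N-1$. Summing it over all classes with $m=|S|\geq2$, we see that the integral is at least
\[
N(N-1)\,b_v-2\sum_{i\neq j}(x_i|x_j)_v .
\]
Hence $\sum_vb_v\leq 32h(A)/N+4\max_ih(x_i)$, and Proposition~\ref{prop:arakelov} completes the proof.
\end{proof}

We turn to local dynamics, for which our reference is \cite[Chapters~8--10]{BR}. Fix a place $v$, and work over the completed algebraic closure of $K_v$, which has residue characteristic zero. The pairing $(\cdot|\cdot)$ extends to the Berkovich line as the Gromov product based at the Gauss point. The \emph{depth} $\dep(\zeta)=(\zeta|\zeta)$ is the distance from $\zeta$ to the Gauss point.

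Let $f$ have degree $d$, and choose a homogeneous lift $\tilde f$ whose largest coefficient has absolute value $1$. Put
\[
r=-\log|\Res\tilde f|,\qquad t(x)=\log\frac{\|\tilde f(\tilde x)\|}{\|\tilde x\|^d},\qquad u=\sum_{j\geq0}d^{-j-1}\,t\circ f^j ,
\]
where $\tilde x$ is any lift of $x$. Both $t$ and $u$ extend continuously to the Berkovich line and take values in $[-r,0]$. The Arakelov--Green function of $f$ is
\[
g(\zeta,\xi)=(\zeta|\xi)+u(\zeta)+u(\xi)+\frac{r}{d(d-1)} .
\]
It differs from $(\zeta|\xi)$ by at most $2r$, and has the following standard properties.
\begin{enumerate}
\item[(G1)] For a classical point $w$, we have $g(f(\zeta),w)=\sum_{f(w')=w}g(\zeta,w')$, with multiplicities.
\item[(G2)] On hyperbolic space, $g(\zeta,\xi)$ is the energy pairing of $\delta_\zeta-\mu_f$ with $\delta_\xi-\mu_f$, where $\mu_f$ is the equilibrium measure. Thus $\|\nu\|^2=\iint g\,d\nu\,d\nu$ is a positive semidefinite form on finitely supported signed measures there.
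\item[(G3)] If a disk $\{|x-w|<\rho\}$ lies in the Fatou set, then $g(x,w)+\log|x-w|$ is constant on it. This holds in any coordinate.
\item[(G4)] For distinct $x,y\in\PP^1(K)$, we have $\sum_vg_v(x,y)=\hhat(x)+\hhat(y)$, where $\hhat=h+\sum_vu_v$ is the canonical height of $f$.
\end{enumerate}

We also need a modulus of continuity for $u$. Since $\|\tilde f(\tilde x)\|\geq e^{-r}$ when $\|\tilde x\|=1$, we have $(f(x)|f(y))\geq(x|y)-2r$, and $t(x)=t(y)$ whenever $(x|y)>r$. Let $T$ be a positive integer, and let $x^*$ be the point of depth $2Tr$ on the path from the Gauss point to a classical point $x$. Then the first $T$ terms of the series for $u$ agree at $x$ and $x^*$, so
\begin{equation}\label{eq:holder}
|u(x)-u(x^*)|\leq2^{-T}r .
\end{equation}

The \emph{critical height} of $f$ is $\hcrit(f)=\sum_c\hhat(c)$, summed over the critical points with multiplicity. The numbers $L_v$ in the next lemma are the local Lyapunov exponents.

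\begin{lemma}\label{lem:depth}
There are real numbers $L_v$, equal to zero when $r_v=0$, with $\sum_vL_v=\hcrit(f)$ and with the following property. For every $k\geq1$ and every type~II point $\zeta$ at $v$,
\[
\dep(\zeta)\geq kL_v-2r_v-\sum_wg_v(\zeta,w),
\]
where $w$ runs over the $2d^k-2$ critical points of $f^k$.
\end{lemma}

\begin{proof}
The spherical derivative of $f$ is $f^\#(x)=|\det D\tilde f(\tilde x)|\,\|\tilde x\|^2/\|\tilde f(\tilde x)\|^2$. Factoring the determinant and using $t=du-u\circ f$, we find a constant $L_v$ such that
\begin{equation}\label{eq:lyap}
\log f^\#(\zeta)=L_v-\sum_cg(\zeta,c)+2u(f(\zeta))-2u(\zeta).
\end{equation}
This holds at classical points, and hence everywhere by continuity. At a non-critical $x\in\PP^1(K)$, the product formula gives $\sum_v\log f^\#_v(x)=2h(x)-2h(f(x))$. Summing \eqref{eq:lyap} over $v$ and using (G4), we obtain $\sum_vL_v=\hcrit(f)$.

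In residue characteristic zero there is no distortion: $\rad f(\zeta)=\|f'\|_\zeta\rad\zeta$ for $\zeta$ of type~II (see \cite[Lemma~3.3]{BIJL}). In spherical terms,
\[
\dep(\zeta)-\dep(f(\zeta))=\log f^\#(\zeta).
\]
If $r_v=0$, evaluating at the Gauss point gives $L_v=0$. In general, add this identity along the first $k$ points of the orbit of $\zeta$, and use \eqref{eq:lyap}, (G1), and $\dep(f^k(\zeta))\geq0$.
\end{proof}

\section{Points of small height}\label{sec:small}

\begin{defn}
A \emph{family} is an irreducible complex affine variety $Z$ of positive dimension, with a morphism $z\mapsto f_z$ to $\Rat_d$ and morphisms $c_1,\ldots,c_{2d-2}:Z\to\PP^1$ listing the critical points. We require that the map $Z\to\Md$ have finite fibers and that its image avoid $\cE$.
\end{defn}

For $z\in Z(\Fbar)$, the map $f_z$ has $r_v=0$ wherever $z$ is integral. By the product formula and Lemma~\ref{lem:heights}(a), there is a constant $C_0$, depending only on the family, such that
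\begin{equation}\label{eq:res}
\sum_vr_v=2d\,h(f_z)\leq C_0h(z),\qquad\text{and hence}\qquad 0\leq h-\hhat\leq C_0h(z).
\end{equation}

The goal of this section is the following statement.

\begin{prop}\label{prop:small}
Given a family $Z$ and numbers $D$ and $\kappa$, there are an integer $M$, a number $\epsilon>0$, and a dense open set $Z^\circ\subseteq Z$ with the following property. Suppose that $z\in Z^\circ(\Fbar)$ has degree at most $D$, and that $\PP^1(F(z))$ contains $M$ points of canonical height at most $\epsilon h(z)$ for $f_z$. Then $\kappa h(z)\leq s_\alpha$.
\end{prop}

We first prove a local estimate: points of small energy must cluster to a depth that is a large multiple of the Lyapunov exponent. For distinct $x_1,\ldots,x_N\in\PP^1(K)$, define $b_v$ by \eqref{eq:bdef}, and put
\[
\sigma_v=\frac1{N^2}\sum_{i\neq j}g_v(x_i,x_j).
\]
Part~(a) below is a weak form of an estimate of Baker \cite{baker}.

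\begin{lemma}\label{lem:local}
The following hold at every place $v$.
\begin{enumerate}
\item[(a)] $\sigma_v\geq-\eta_Nr_v$, where $\eta_N$ depends only on $N$ and tends to $0$ as $N\to\infty$.
\item[(b)] For each $k\geq1$ there are $Q\geq1$ and $N_0$, depending only on $d$ and $k$, such that if $N\geq N_0$, then
\[
b_v\geq kL_v-5r_v-2Q\sigma_v .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We drop $v$ from the notation. If $r=0$, then $L=0$ and $\sigma\geq0$, and both claims are trivial. Assume $r>0$, fix a positive integer $T$, and define $x^*$ as in \eqref{eq:holder}. Let $\nu^*$ be the average of the point masses at $x_1^*,\ldots,x_N^*$. Since $(x_i^*|x_j^*)\leq(x_i|x_j)$ and $g(x^*,x^*)\leq(2T+2)r$, we have
\begin{equation}\label{eq:energy}
0\leq\|\nu^*\|^2\leq\sigma+\Big(2^{1-T}+\frac{2T+2}{N}\Big)r .
\end{equation}
Taking $T=\lceil\log_2N\rceil$ proves (a).

For (b), let $\zeta_i$ be the point on the path from the Gauss point to $x_i$ of depth
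\[
\min\Big\{2Tr,\ \max_{j\neq i}\,(x_i|x_j)\Big\},
\]
and let $\nu$ be the average of the point masses at the $\zeta_i$. The segments $[\zeta_i,x_i^*]$ have disjoint interiors. The measures $\delta_{x_i^*}-\delta_{\zeta_i}$ are therefore orthogonal, and the squared norm of each is the length of its segment. Thus $\|\nu-\nu^*\|^2\leq2Tr/N$, and \eqref{eq:energy} gives
\begin{equation}\label{eq:energy2}
\|\nu\|^2\leq2\sigma+\Big(2^{2-T}+\frac{8T+4}{N}\Big)r .
\end{equation}

For any classical point $w$ we have $(\zeta_i|w)=(\zeta_i|w^*)$. By \eqref{eq:holder} and the Cauchy--Schwarz inequality,
\[
\int g(\zeta,w)\,d\nu(\zeta)\leq\|\nu\|\sqrt{(2T+2)r}+2^{-T}r .
\]
Now integrate Lemma~\ref{lem:depth} against $\nu$, and put $Q=d^{2k}(2T+2)$. We obtain
\begin{align*}
b\geq\int\dep\,d\nu&\geq kL-2r-2\|\nu\|\sqrt{Qr}-2^{1-T}d^kr\\
&\geq kL-3r-Q\|\nu\|^2-2^{1-T}d^kr .
\end{align*}
Choose $T$ so large that $2^{2-T}Q+2^{1-T}d^k\leq1$, and then take $N_0=Q(8T+4)$. Substituting \eqref{eq:energy2} proves (b).
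\end{proof}

Next we need the Lyapunov exponents to account for a definite part of the height. The argument is Ingram's \cite{ingram}.

\begin{lemma}\label{lem:ingram}
For every family $Z$ there are $c>0$ and a dense open set $Z^\circ$ such that $\hcrit(f_z)\geq c\,h(z)$ for all $z\in Z^\circ(\Fbar)$.
\end{lemma}

\begin{proof}
By McMullen's theorem \cite{mcmullen}, there is an $n$ such that the multipliers at the fixed points of $\phi=f_z^n$ determine $z$ up to finitely many choices. By Lemma~\ref{lem:heights}(b), on a dense open set we have
\begin{equation}\label{eq:mcm}
h(z)\leq C\sum_{\phi(\gamma)=\gamma}h(\lambda_\gamma),
\end{equation}
where $\lambda_\gamma$ is the multiplier of $\gamma$.

Fix $\gamma$ with $\lambda_\gamma\neq0$, and let $v$ be a place with $|\lambda_\gamma|_v<1$. Since the residue characteristic is zero, \cite[Theorem~4.1]{BIJL} gives a disk about $\gamma$ that is attracted to $\gamma$, is mapped injectively into itself by $\phi$, and contains a critical value $w\neq\gamma$ of $\phi$. On this disk $\phi$ multiplies distances by $|\lambda_\gamma|_v$. So for every $j\geq1$ we have $\phi^j(w)\neq\gamma$, and by (G3),
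\[
g_v(\phi^j(w),\gamma)=g_v(w,\gamma)+j\log|\lambda_\gamma|_v^{-1}.
\]
Now sum $g_v(\phi^j(w),\gamma)$ over all places and over all critical values $w$ with $\phi^j(w)\neq\gamma$. There are fewer than $2d^n$ of these, each with $\hhat(w)\leq d^n\hcrit(f_z)$, and $g_v\geq-2r_v$ always. By (G4) and \eqref{eq:res},
\[
j\,h(\lambda_\gamma)\leq2d^n\big(d^{n(j+1)}\hcrit(f_z)+2C_0h(z)\big).
\]
Insert this into \eqref{eq:mcm}, and take $j$ so large that the resulting coefficient of $h(z)$ on the right is at most $1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:small}]
Take $c$ and $Z^\circ$ from Lemma~\ref{lem:ingram}, and choose $k$ with
\begin{equation}\label{eq:k}
kc\geq16\kappa+64D^2+9C_0+8 .
\end{equation}
Take $Q$ and an even $N\geq\max\{N_0,6\}$ as in Lemma~\ref{lem:local}(b). Finally, choose $M\geq N$ and $0<\epsilon\leq1/Q$ such that $N^2(2\epsilon+C_0\eta_M)\leq1$.

Let $K=F(z)$, and consider first all $M$ points. By (G4) we have $\sum_v\sigma_v\leq2\epsilon h(z)$. Applying Lemma~\ref{lem:local}(a) at the places with $r_v>0$, we find
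\[
\sum_{v:\,r_v=0}\ \frac1{M^2}\sum_{i\neq j}(x_i|x_j)_v\leq(2\epsilon+C_0\eta_M)\,h(z).
\]
By averaging over subsets, we may select $N$ of the points, say $x_1,\ldots,x_N$, for which
\[
\sum_{v:\,r_v=0}\ \sum_{i\neq j}(x_i|x_j)_v\leq h(z).
\]
The prime divisors of $X$ that lie below a place contributing to this sum have total weight at most $Dh(z)$. Adding them to the divisor $\Delta_z$ of Lemma~\ref{lem:heights}(c), we obtain a divisor $\Delta$ that satisfies the hypothesis of Lemma~\ref{lem:hyper} and has $\alpha\cdot\Delta\leq4D^2h(z)$. Also $h(x_i)\leq(1+C_0)h(z)$ by \eqref{eq:res}. Hence, for these $N$ points,
\[
\sum_vb_v\leq16s_\alpha+(64D^2+4C_0+4)\,h(z).
\]
On the other hand, summing Lemma~\ref{lem:local}(b) over all places gives
\[
\sum_vb_v\geq k\,\hcrit(f_z)-5C_0h(z)-4Q\epsilon h(z)\geq(kc-5C_0-4)\,h(z).
\]
These two bounds and \eqref{eq:k} give $\kappa h(z)\leq s_\alpha$.
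\end{proof}

\begin{remark}
Proposition~\ref{prop:small} fails for flexible Latt\`es maps, whose critical height is zero. Over the modular curve $X_1(n)$ such a map has at least $n/2$ rational preperiodic points, while the ratio of the genus to the degree of the $j$-map stays bounded.
\end{remark}

\section{Preperiodic curves}\label{sec:curves}

A relation between two critical orbits places a point on a preperiodic curve in $\PP^1\times\PP^1$. We first bound the height of such a point when the curve has genus at least two. We then show that, up to a shift in time, only finitely many preperiodic curves have smaller genus.

\begin{prop}\label{prop:KP}
Let $Z$ be an irreducible affine variety, and let $\Gamma\subseteq Z\times\PP^1\times\PP^1$ be a closed subset whose generic fiber is a geometrically irreducible curve of geometric genus at least $2$. Given $D$, there are a dense open set $Z^\circ$ and a constant $C$ such that
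\[
h(x)+h(y)\leq C\,(s_\alpha+h(z))
\]
whenever $z\in Z^\circ(\Fbar)$ has degree at most $D$ and $(x,y)\in\Gamma_z(F(z))$.
\end{prop}

\begin{proof}
After shrinking $Z$, the normalization $\cY\to Z$ of $\Gamma$ is a smooth projective family of curves, and $\cY\to\Gamma$ is an isomorphism outside a subset that is finite over $Z$. The coordinates of a point in that subset satisfy fixed equations over $Z$, and so have height at most $Ch(z)$. We may therefore assume that $(x,y)$ lifts to $\cY(F(z))$.

We use the construction of Kodaira and Parshin \cite{parshin}. For a point $p\in\cY$, consider the triple covers of the fiber through $p$ that have monodromy group $S_3$, are totally ramified over $p$, and are unramified elsewhere. Such covers exist and have no automorphisms. They are parametrized by a finite \'etale cover $\cY'\to\cY$, which carries a smooth projective family of curves. A curve has only finitely many non-constant maps to a given curve of genus at least $2$. By Torelli's theorem, the map $\cY'\to\mathcal{A}_g$ given by the Jacobians is therefore finite on each fiber of $\cY'\to Z$.

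Since $Z$ is affine, it follows that $\lambda$ is ample on $\cY'$, and so $m\lambda-\mathcal{O}(1,1)$ is globally generated there for some $m$. Choose a projective compactification of $\cY'$ to which all these maps extend. Its boundary is the preimage of the hyperplane at infinity of $Z$, because $\cY'\to Z$ is proper. The generating sections have poles of bounded order along it. Hence
\[
h(x)+h(y)\leq m\,h(A)+m'h(z),
\]
where $A$ is the Jacobian attached to a lift of our point to $\cY'$.

At a place not above $\Delta_z$, the point of $\cY$ is integral by properness. The field of definition of its lift is unramified there, and $A$ has good reduction. Proposition~\ref{prop:arakelov} and Lemma~\ref{lem:heights}(c) now give $h(A)\leq g(s_\alpha+3D^2h(z))$.
\end{proof}

\begin{defn}
Let $f$ have degree $d$ over an algebraically closed field of characteristic zero. Let $\cC(f)$ be the set of irreducible curves in $\PP^1\times\PP^1$ that are preperiodic under $f\times f$, have geometric genus at most $1$, and whose two projections have degrees $e_1,e_2$ satisfying
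\[
0<e_2\leq e_1\leq d\,e_2 .
\]
Let $e(f)\leq\infty$ be the sum of $e_1$ over all curves in $\cC(f)$.
\end{defn}

The diagonal belongs to $\cC(f)$. A curve and its image under $f\times f$ have the same ratio $e_1/e_2$. Hence $\cC(f)$ is forward invariant, and each component of the preimage of a curve in $\cC(f)$ either lies in $\cC(f)$ or has genus at least $2$.

Over $\CC$, let $\mu_f$ be the measure of maximal entropy. It has no atoms, and its local potentials are continuous and vary continuously with $f$. By a \emph{symmetry} of $f$ on a disk $B$ centered in the Julia set, we mean a holomorphic map $\tau:B\to\PP^1$ such that $\tau^*\mu_f$ is a positive multiple of $\mu_f|_B$.

\begin{theorem}[\textbf{Levin} \cite{levin}]\label{th:levin}
If $f$ is not exceptional, then every normal family of symmetries of $f$ on $B$ with no constant limit is finite.
\end{theorem}

\begin{lemma}\label{lem:compact}
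The function $e$ is finite and bounded on every compact set of non-exceptional maps in $\Rat_d(\CC)$.
\end{lemma}

\begin{proof}
Let $\pi_1,\pi_2$ be the projections from the normalization of a curve in $\cC(f)$. We first recall that
\begin{equation}\label{eq:measure}
\pi_1^*\mu_f/e_1=\pi_2^*\mu_f/e_2 .
\end{equation}
If the curve has period $p$, its return map $\psi$ multiplies both sides by $d^p$. Their difference is $dd^cw$ for a continuous function $w$, and $w\circ\psi-d^pw$ is constant. Comparing oscillations shows that $w$ is constant. The preperiodic case follows by pulling back.

Suppose that the lemma fails. Then there are non-exceptional maps $f_i$ converging to a non-exceptional $f$, and finite subsets of $\cC(f_i)$ whose total degrees $n_i$ over the first factor tend to infinity. Write $\mu_i=\mu_{f_i}$. Fix eight disjoint disks centered in the Julia set of $f$. By the Riemann--Hurwitz formula, the maps $\pi_1$ on the chosen curves have at most $2n_i$ ramification points in all, counted with multiplicity. After passing to a subsequence, at most $n_i/4$ of them lie over one fixed disk $B$. A component of degree $m\geq2$ over $B$ contains at least $m/2$ ramification points, so at least $n_i/2$ components have degree one. These give distinct holomorphic maps $\beta=\pi_2\circ\pi_1^{-1}:B\to\PP^1$, and by \eqref{eq:measure},
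\[
\beta^*\mu_i=\rho\,\mu_i|_B\qquad\text{with }1/d\leq\rho\leq1 .
\]

All these maps together form a normal family. Otherwise Zalcman's lemma would rescale a sequence of them to a non-constant meromorphic function on $\CC$. That function would pull $\mu_f$ back to zero, because $\mu_f$ has no atoms, and this contradicts Picard's theorem.

Since $n_i\to\infty$, after passing to a subsequence there are two distinct such maps $\beta_i,\beta_i'$ for $f_i$ with a common limit. The limit pulls $\mu_f$ back to a non-zero measure, so it is non-constant. It is therefore injective near some repelling periodic point of $f$ in $B$. On a fixed neighborhood of that point, the maps $\tau_i=\beta_i^{-1}\circ\beta_i'$ multiply $\mu_i$ by constants and tend to the identity, but are not the identity. The periodic point persists for $f_i$. Choose linearizing coordinates, converging with $i$, in which the return map of $f_i$ is $x\mapsto\lambda_ix$. For $k\geq0$, the maps
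\[
\tau_{i,k}(x)=\lambda_i^k\,\tau_i(\lambda_i^{-k}x)
\]
multiply $\mu_i$ by the same constant as $\tau_i$ on a fixed small disk, as long as their values remain in the chart.

Suppose that $\tau_i(0)\neq0$ for infinitely many $i$. Given a small $\eta>0$, choose $k_i$ with $\eta/|\lambda_i|<|\lambda_i^{k_i}\tau_i(0)|\leq\eta$. A subsequence of the maps $\tau_{i,k_i}$ converges to a translation $x\mapsto x+a$ with $0<|a|\leq\eta$, and this translation is a symmetry of $f$. As $\eta$ is arbitrary, this contradicts Theorem~\ref{th:levin}.

Thus $\tau_i(0)=0$ for large $i$. For fixed $i$, the maps $\tau_{i,k}$ converge to $x\mapsto a_ix$ as $k\to\infty$, where $a_i=\tau_i'(0)$. By Theorem~\ref{th:levin} for $f_i$, they are finite in number, so $\tau_i(x)=a_ix$. Here $a_i\neq1$ and $a_i\to1$. Given a small $\eta>0$, let $m_i$ be the least positive integer with $|a_i^{m_i}-1|\geq\eta$. A subsequence of the iterates $\tau_i^{m_i}$ converges to $x\mapsto ax$ with $|a-1|=\eta$. Each iterate multiplies $\mu_i$ by a constant on a fixed disk, and both limit measures are non-zero, so this map is a symmetry of $f$. Again this contradicts Theorem~\ref{th:levin}.
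\end{proof}

The PCF locus is not relatively compact in $\Md(\CC)$, but the height bound of \cite{BIJL} makes up for this.

\begin{cor}\label{cor:uniform}
There is a constant $E=E(d)$ such that $e(f)\leq E$ whenever $f$ is the map at the geometric generic point of a special subvariety $V\not\subseteq\cE$.
\end{cor}

\begin{proof}
Suppose first that $f$ is a non-exceptional PCF map. By \cite[Theorem~1.1]{BIJL}, its coordinates in $\Md$ are algebraic numbers of bounded Weil height. (The bound there is stated in terms of multipliers; for an ample height see \cite{ingram}.) Let $q_1,\ldots,q_m$ be polynomials over $\QQ$ defining $\cE$, and choose $j$ with $q_j(f)\neq0$. Then $1/q_j(f)$ also has bounded height. By averaging over the complex embeddings, we find one in which the coordinates of $f$ and the number $1/q_j(f)$ are all bounded by a constant depending only on $d$.

Thus a Galois conjugate of $f$ lies in a fixed compact subset of $\Md(\CC)\setminus\cE$. That subset is covered by the image of a compact set of non-exceptional maps in $\Rat_d(\CC)$. Since $e$ is invariant under change of coordinates and under Galois conjugation, Lemma~\ref{lem:compact} gives $e(f)\leq E$.

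For general $V$, a finite subset of $\cC(f)$ spreads out over a dense open subset of a finite cover of $V$. After shrinking, its members specialize to distinct irreducible preperiodic curves of the same degrees and genera. That open set contains a non-exceptional PCF map, so the total degree is at most $E$.
\end{proof}

For curves of bounded degree, DeMarco and Mavraki \cite[Theorem~1.2]{DM} bound periods and preperiods uniformly over all non-exceptional maps. What we need from Corollary~\ref{cor:uniform} is the bound on the degree itself.

\section{Proof of Theorems~\ref{th:height} and~\ref{th:portraits}}\label{sec:proof}

Let $Z_0\subseteq\Md$ be an irreducible subvariety of positive dimension, not contained in $\cE$. Let $f$ be the map at its geometric generic point. The algebraic closure of $\CC(Z_0)$ is isomorphic to $\CC$ as a field, so $\cC=\cC(f)$ is finite by Lemma~\ref{lem:compact}. Let $\cC'$ be the finite set of those components of preimages of curves in $\cC$ that do not lie in $\cC$. Every curve in $\cC'$ has genus at least $2$.

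Choose a finite extension of $\CC(Z_0)$ over which $f$, its critical points, and all these curves are defined. Spreading out gives a family $Z$ that is finite and \'etale over a dense open subset of $Z_0$. We may assume that each $\Gamma\in\cC\cup\cC'$ has irreducible fibers $\Gamma_z$ of constant bidegree. We may also assume that, for $\Gamma\in\cC$, the preimage of $\Gamma_z$ is the union of the specializations of the components of the preimage of $\Gamma$. We always shrink $Z$ by shrinking its image in $Z_0$.

By a \emph{relation} we mean a condition on $z$ of the form
\begin{equation}\label{eq:relation}
\big(f_z^m(c_i(z)),\,f_z^n(c_j(z))\big)\in\Gamma_z ,
\end{equation}
where $m,n\geq0$ and $\Gamma\in\cC\cup\cC'$. We allow $i=j$. A relation is \emph{new} if it does not hold identically on $Z$.

\begin{prop}\label{prop:new}
Given $D$ and $\kappa$, we may shrink $Z$ so that $\kappa h(z)\leq s_\alpha$ for every $z\in Z(\Fbar)$ of degree at most $D$ that satisfies a new relation.
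\end{prop}

\begin{proof}
Let $I$ be the set of indices $i$ for which $c_i$ is wandering at the generic point. Shrink $Z$ so that Proposition~\ref{prop:small} holds, with constants $M$ and $\epsilon$, and so that the first $M$ points in the orbit of $c_i(z)$ are distinct for all $z$ and all $i\in I$. Put $\epsilon'=d^{-M}\epsilon$. If $\hhat(c_i(z))\leq\epsilon'h(z)$ for some $i\in I$, then Proposition~\ref{prop:small} gives the result. The result is also trivial if $h(z)=0$. We may therefore assume that
\begin{equation}\label{eq:large}
\hhat(c_i(z))>\epsilon'h(z)>0\qquad\text{for all }i\in I .
\end{equation}

Shrink $Z$ again so that Proposition~\ref{prop:KP} holds for every curve in $\cC'$, with a common constant $C_1$. There is also a constant $C_2$ with the following property: if $(x,y)$ lies on $\Gamma_z$ for some $\Gamma\in\cC$, and one of $x,y$ is a critical point, then both have height at most $C_2h(z)$. Indeed, the other coordinate is a root of a non-zero binary form whose coefficients have height bounded by Lemma~\ref{lem:heights}(a). Choose $n_0\geq1$ with
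\[
d^{n_0}\epsilon'\geq\max\{C_2,\ C_1(\kappa+1)\}.
\]
Call the exponent $m$ in \eqref{eq:relation} \emph{large} if $i\in I$ and $m\geq n_0$, and similarly for $n$. The relations with no large exponent impose only finitely many different conditions on $z$, since the critical points outside $I$ have finite orbits. Shrink $Z$ so that none of the new ones among them is satisfied anywhere.

Now let $z$ satisfy a new relation \eqref{eq:relation}, and choose one with $m+n$ minimal. We claim that $\Gamma\in\cC'$ or $\min\{m,n\}=0$. Otherwise the point with exponents $m-1$ and $n-1$ lies on the specialization of a component of the preimage of $\Gamma$. This is again a relation, and it is new, since if it held identically then so would \eqref{eq:relation}. That contradicts minimality.

One of the two exponents is large. The two cases are handled in the same way, so suppose that it is $m$, and put $x=f_z^m(c_i(z))$. By \eqref{eq:res} and \eqref{eq:large},
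\[
h(x)\geq\hhat(x)>d^{n_0}\epsilon'h(z).
\]
If $\Gamma\in\cC$, then $n=0$ by the claim, and so $h(x)\leq C_2h(z)$, which is impossible. Hence $\Gamma\in\cC'$, and Proposition~\ref{prop:KP} gives
\[
C_1(\kappa+1)\,h(z)\leq h(x)\leq C_1\,(s_\alpha+h(z)). \qedhere
\]
\end{proof}

A point $z_0$ in the image of $Z$ has lifts $z$ of degree at most a constant times its own, and $h(z_0)\leq Ch(z)$ by Lemma~\ref{lem:heights}(a). Applying Proposition~\ref{prop:new} with larger $D$ and $\kappa$, we may therefore shrink $Z$ so that the following holds.
\begin{enumerate}
\item[($*$)] If $z_0\in Z_0(\Fbar)$ has degree at most $D$ and has a lift to $Z$ satisfying a new relation, then $\kappa h(z_0)\leq s_\alpha$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{th:height}]
Suppose that infinitely many special subvarieties are exceptions. They have positive dimension, since constant points have height zero. Let $Z_0$ be a minimal closed subset of $\Md$ containing infinitely many of them. Then $Z_0$ is irreducible of dimension at least $2$, so it is not contained in $\cE$. Every proper closed subset of $Z_0$ contains only finitely many exceptions. Construct $Z$ as above, satisfying ($*$).

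We shrink $Z$ once more. Let $E$ be the constant of Corollary~\ref{cor:uniform}. Consider the pairs $(z,\Gamma)$ in which $\Gamma$ is an irreducible curve with $0<e_2\leq e_1\leq\min\{de_2,E\}$ that has period at most $E$ under $f_z\times f_z$. They form a constructible subset of the product of $Z$ with finitely many linear systems. Each such curve has genus at most $1$, because it has an endomorphism of degree greater than one. Over the geometric generic point of $Z$, it therefore belongs to $\cC$. By Chevalley's theorem, we may assume that in every such pair, $\Gamma$ is the specialization of a member of $\cC$.

Some exception $V\subsetneq Z_0$ meets the image of $Z$; let $V^\circ$ be the intersection. Let $V'$ be a component of its preimage in $Z$ that maps onto $V^\circ$, and let $\xi$ be the geometric generic point of $V'$. We show that $\xi$ satisfies a new relation. By Theorem~\ref{th:dao},
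\[
\iota(V)=\dim V<\dim Z_0\leq\iota(Z_0).
\]
There are thus two possibilities. The first is that a critical point that is wandering over $Z$ becomes preperiodic at $\xi$. This is a new relation, with $\Gamma$ the diagonal.

The second is that two critical points $c_i,c_j$ that are independent over $Z$ remain wandering at $\xi$, but are no longer independent there. The closure of the orbit of $(c_i(\xi),c_j(\xi))$ then contains a periodic curve that dominates both factors and passes through a point of the orbit. Applying $f_\xi\times\mathrm{id}$ or $\mathrm{id}\times f_\xi$ to a periodic curve gives another periodic curve, and multiplies or divides $e_1/e_2$ by $d$. We thus obtain a periodic curve $\Gamma\in\cC(f_\xi)$ containing $(f_\xi^m(c_i(\xi)),f_\xi^n(c_j(\xi)))$ for some $m,n\geq0$. The whole cycle of $\Gamma$ lies in $\cC(f_\xi)$, so by Corollary~\ref{cor:uniform}, both $e_1$ and the period are at most $E$. Hence $\Gamma$ is the specialization of a member of $\cC$, and $\xi$ satisfies a relation. The relation is new, because $c_i$ and $c_j$ are independent over $Z$.

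In either case the new relation holds along all of $V'$. By ($*$), every point of $V^\circ(\Fbar)$ of degree at most $D$ satisfies \eqref{eq:goal}. So $V$ is not an exception, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:portraits}]
Each map in (a) or (b) is given by a point $z_0\in\Md(\Fbar)$ of degree at most $D$ with $h(z_0)>s_\alpha$, for a suitable pair $(X,\alpha)$. In case (a) we take $X=\PP^1$. In case (b) we take a resolution of the closure of the subvariety, and Lemma~\ref{lem:CP} with $B=H$ provides $\alpha$.

Suppose that there is an infinite sequence of such points with distinct portraits, and let $V_1,V_2,\ldots$ be the closures of their images in $\Md$. These have positive dimension, and they are distinct, since $V_i$ determines the portrait. Let $Z_0$ be a minimal closed subset containing infinitely many of them. As before, $Z_0$ is irreducible of dimension at least $2$, and we construct $Z$ satisfying ($*$).

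Infinitely many of our points lift to $Z$, and at most one has the portrait of the generic point of $Z$. Any other lift satisfies an equation $f^m(c_i)=f^n(c_j)$ that does not hold identically on $Z$. This is a new relation with $\Gamma$ the diagonal, so ($*$) with $\kappa=1$ gives $h(z_0)\leq s_\alpha$, a contradiction.
\end{proof}

\end{document}
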